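\documentclass[a4paper,11pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{thmn}{Theorem}
\newtheorem{corn}[thmn]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\Sob}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Harmonic gradients and conformal removability of H\"older and Weierstrass graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the graph of a continuous function is conformally removable if and only if it is removable for continuous Sobolev functions, and that non-removability is always witnessed by a harmonic gradient. We deduce that $2/3$ is the exact H\"older exponent for the conformal removability of graphs. It is also the threshold for Weierstrass functions of large base and for fractional Brownian motion. In particular, the graph of Brownian motion is not conformally removable.
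\end{abstract}

\section{Introduction and main results}

A continuous function of a complex variable which is analytic on both sides of a smooth curve is analytic across it. This principle goes back to Painlev\'e (1888), and Besicovitch (\cite{Bes}, 1931) extended it to compact sets of $\sigma$-finite length. The best known curves that escape these theorems are the graphs of the Weierstrass functions
$$
f_{b,\alpha}(x)=\sum_{n=0}^\infty b^{-n\alpha}\cos(2\pi b^nx),
$$
whose nowhere differentiability in the whole range $b>1$, $0<\alpha\le1$ is due to Hardy (\cite{Ha}, 1916). For $\alpha<1$ the graph has Hausdorff dimension $2-\alpha$. This was shown by Shen \cite{Sh} for integer $b$ (see also \cite{RS}) and very recently in \cite{W} for every $b$. Since a set of dimension greater than one carries a measure with continuous Cauchy transform, Painlev\'e's principle fails on these graphs. The problem is much more delicate when the function is required to be injective, and this is the form in which it appears in conformal welding and in complex dynamics. See \cite{Yo} for a survey.

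We identify $z=x+iy\in\C$ with $(x,y)\in\R^2$. A compact set $E\subset\C$ is \textbf{conformally removable} if every homeomorphism of $\C$ which is analytic in $\C\setminus E$ is of the form $az+c$. Let $\Sob(E)$ be the class of continuous, compactly supported functions $u:\R^2\to\R$ whose restriction to $\R^2\setminus E$ belongs to $W^{1,2}(\R^2\setminus E)$. We say that $E$ is \textbf{Sobolev removable} if $\Sob(E)\subset W^{1,2}(\R^2)$.

Sobolev removability implies conformal removability. Whether the converse holds is a question of Jones (\cite{Jo}; see also \cite{JS}, \cite{Yo}). The first property is linear and local, whereas it is not clear that the second is even local. Examples of non-removable homeomorphisms have usually required constructions adapted to each set, as in \cite{Bi} and \cite{Nt}.

For graphs the following results are known. We denote by $\Gamma_I(f)$ the graph of a continuous function $f$ over a compact interval $I$, and by $Lip_\alpha$ the H\"older class of exponent $\alpha$.

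\medskip
\noindent\textbf{Theorem A} (Kaufman \cite{K1}, \cite{K2}). For each $\alpha<1/2$ there is $f\in Lip_\alpha$ whose graph is not conformally removable.

\medskip
\noindent\textbf{Theorem B} (Jones and Smirnov \cite{JS}, Tecu \cite{Te}).
\begin{enumerate}
\item If $f\in Lip_\alpha$ and $\alpha>2/3$, then the graph of $f$ is Sobolev removable.
\item For each $\alpha<2/3$ there is $f\in Lip_\alpha$ whose graph is not Sobolev removable.
\end{enumerate}

\noindent\textbf{Theorem C} (Doherty and Miller \cite{DM}). Almost surely, the graph of one-dimensional Brownian motion is not Sobolev removable.

\medskip
To our knowledge, conformal removability had not been decided for the classes $Lip_\alpha$ with $1/2\le\alpha\le2/3$, nor for the Brownian graph. The difficulty lies in turning a function $u\in\Sob(E)$ into a homeomorphism. The natural candidate is the shear $(x+u,y)$, but its distortion off $E$ is unbounded unless one has pointwise bounds on $\nabla u$.

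Our starting point is the work of Donaire, Llorente and Nicolau \cite{DLN}. They study Weierstrass series through the gradient of a harmonic function, and ask which harmonic gradients are quasi-regular. In the plane a harmonic gradient is anti-analytic, so the only possible obstruction lies on a singular set. We will see that such gradients detect every non-removable graph.

We say that a compact set $E$ satisfies \textbf{condition $\V$} if almost every vertical line meets $E$ in an at most countable set. Graphs satisfy this condition, and so do all compact sets whose projection on the $x$-axis has length zero. Condition $\V$ implies that $m_2(E)=0$, where $m_2$ denotes area. The logarithmic potential of a compactly supported measure $\mu$ is
$$
\psi_\mu(z)=\frac1{2\pi}\int\log|z-\zeta|\,d\mu(\zeta).
$$
Our main result answers Jones' question for this class of sets.

\begin{thmn}\label{T1}
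Let $E\subset\C$ be a compact set satisfying condition $\V$. The following are equivalent.
\begin{enumerate}
\item $E$ is not conformally removable.
\item $E$ is not Sobolev removable.
\item There is a nonzero finite positive measure $\mu$ on $E$ such that $\psi_\mu\in C^1(\R^2)$ and $\partial_y^2\psi_\mu\le1$ in the sense of distributions.
\item There is a homeomorphism $F$ of $\C$, analytic in $\C\setminus E$, such that $m_2(F(E))>0$ and $|F(z)-F(z')|\ge|z-z'|$ for all $z,z'$.
\end{enumerate}
\end{thmn}

The homeomorphism in part 4 is the complex conjugate of the gradient of $x^2-y^2+\psi_\mu$. Off $E$ it is given by
$$
F(z)=2z+\frac1{2\pi}\int\frac{d\mu(\zeta)}{z-\zeta}.
$$

\begin{corn}\label{C2}
Let $E$ be a compact set which is a countable union of compact sets $E_j$, each satisfying condition $\V$ after a rotation. Then $E$ is conformally removable if and only if it is Sobolev removable, and this happens if and only if every $E_j$ is conformally removable.
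\end{corn}

In particular, the two notions coincide for every compact set which is locally a graph, and the conformal removability of such a set is a local property. The remaining results deal with concrete graphs. The first one closes the gap between Theorems A and B, including the endpoint.

\begin{thmn}\label{T3}
\begin{enumerate}
\item If $f\in Lip_{2/3}$, then the graph of $f$ is conformally removable.
\item For each $\alpha<2/3$ there is $f\in Lip_\alpha$ whose graph is not conformally removable.
\end{enumerate}
\end{thmn}

Let $\phi:\R\to\R$ be a nonconstant $1$-periodic Lipschitz function, and put $\Lambda=2\Lip(\phi)/\osc(\phi)$. Given $b>1$, $0<\alpha\le1$ and arbitrary real phases $\theta_n$, consider the function of Weierstrass type
\begin{equation}\label{eW}
f(x)=\sum_{n=0}^\infty b^{-n\alpha}\phi(b^nx+\theta_n).
\end{equation}

\begin{thmn}\label{T4}
Let $f$ be as in \eqref{eW} and let $I$ be a nondegenerate compact interval.
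\begin{enumerate}
\item If $\alpha\ge2/3$, then $\Gamma_I(f)$ is conformally removable.
\item If $\alpha<2/3$ and $\min\{b^{1-\alpha},b^{2-3\alpha}\}>32\Lambda$, then $\Gamma_I(f)$ is not conformally removable.
\end{enumerate}
\end{thmn}

For the classical function $f_{b,\alpha}$ one has $32\Lambda=64\pi$.

\begin{thmn}\label{T5}
Let $B$ be a fractional Brownian motion with Hurst index $H\in(0,1)$. Almost surely, the following holds for every nondegenerate compact interval $I\subset[0,1]$: the graph $\Gamma_I(B)$ is conformally removable if and only if $H\ge2/3$. In particular, the graph of Brownian motion is not conformally removable.
\end{thmn}

Two things are not proved here: Jones' question for arbitrary compact sets, and part 2 of Theorem \ref{T4} for small $b$.

The proof of Theorem \ref{T1} has two steps. (i) We replace a function $u\in\Sob(E)$, on each horizontal line, by a best monotone approximation. This produces a positive measure $\mu_0$ on $E$ of finite anisotropic energy. (ii) We solve an obstacle problem among the measures $\mu\le\mu_0$. A maximum principle gives the one-sided bound $\partial_y^2\psi_\mu\le1$, which is all that injectivity requires.

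Several ingredients are borrowed. The approximation in (i) is the isotonic regression of statistics \cite{BBBB}. Step (ii) imitates the construction of equilibrium measures, and the idea of passing to a smaller measure in order to bound a singular integral goes back to Uy \cite{Uy}. Injectivity comes from a form of the classical criterion $\operatorname{Re}F'>0$. Proposition \ref{Pnon} follows the general scheme of \cite{Te} and \cite{DM}. Part 2 of Theorem \ref{T3} and the Brownian case of Theorem \ref{T5} also follow by combining Theorem \ref{T1} with Theorems B and C, but our proofs do not use those theorems.

\medskip
Section 2 collects elementary facts about the class $\Sob(E)$. Steps (i) and (ii) are carried out in Sections 3 and 4, and Theorem \ref{T1} and Corollary \ref{C2} are proved in Section 5. Section 6 gives one criterion for removability and one for non-removability. They are applied to Weierstrass functions in Section 7 and to Brownian motions in Section 8. We end with some open questions in Section 9.

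\section{Some properties of Sobolev functions off a compact set}

In this section $E$ is a compact set of area zero. For $u\in\Sob(E)$ we write $u_x,u_y$ for the partial derivatives of $u$ in $\R^2\setminus E$, regarded as elements of $L^2(\R^2)$. The symbols $\partial_xu,\partial_yu$ denote distributional derivatives in the whole plane. Recall that $u$ is locally absolutely continuous off $E$ on almost every line parallel to an axis. Throughout the paper, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ are the norm and the inner product of $L^2$. Note that Sobolev removability is invariant under invertible affine maps.

The three propositions below are standard, and we include their short proofs.

\begin{prop}\label{Pimp}
If $E$ is Sobolev removable, then it is conformally removable.
\end{prop}
\begin{proof}
Let $F$ be a homeomorphism of $\C$, analytic off $E$. For each disc $D$ we have $\int_{D\setminus E}|F'|^2\le m_2(F(D))<\infty$. Hence the real and imaginary parts of $\varphi F$ belong to $\Sob(E)$ for every test function $\varphi$. So $F\in W^{1,2}_{loc}(\R^2)$ and $\bar\partial F=0$ almost everywhere. By Weyl's lemma $F$ is entire and, being injective, it is affine.
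\end{proof}

\begin{prop}\label{Pvert}
If $E$ satisfies condition $\V$ and $u\in\Sob(E)$, then $\partial_yu=u_y$.
\end{prop}
\begin{proof}
For almost every $x$, the section $E_x=\{y:(x,y)\in E\}$ is countable and $u(x,\cdot)$ is locally absolutely continuous off $E_x$, with derivative $u_y(x,\cdot)\in L^1(\R)$. The continuous function
$$
y\mapsto u(x,y)-\int_{-\infty}^yu_y(x,t)\,dt
$$
is constant on each component of $\R\setminus E_x$. It therefore takes only countably many values, so it is constant. Now apply Fubini's theorem.
\end{proof}

\begin{prop}\label{Punion}
If $E$ is a countable union of Sobolev removable compact sets $E_j$, then $E$ is Sobolev removable.
\end{prop}
\begin{proof}
Let $u\in\Sob(E)$, and let $Z\subset E$ be the closed set of points which have no neighbourhood where $u$ is of class $W^{1,2}$. Since $m_2(E)=0$, we have $u\in\Sob(Z)$. If $Z\ne\emptyset$, Baire's theorem gives an open disc $D$ centered on $Z$ and an index $j$ with $Z\cap D\subset E_j$. For every test function $\varphi$ supported in $D$ we get $\varphi u\in\Sob(E_j)\subset W^{1,2}(\R^2)$, a contradiction.
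\end{proof}

\section{On monotone approximation along horizontal lines}

If $u\in\Sob(E)$, the distribution $\partial_xu-u_x$ is supported on $E$, but it need not be a measure. In this section we replace it by a positive measure.

For $K>0$, let $\mathcal C_K$ be the closed convex set of functions $h\in L^2(\R)$ such that $h(x)+Kx$ agrees almost everywhere with a nondecreasing function. Let $T_K$ be the nearest point projection of $L^2(\R)$ onto $\mathcal C_K$. Then $T_K0=0$ and
\begin{equation}\label{econtr}
\|T_Kh_1-T_Kh_2\|\le\|h_1-h_2\|.
\end{equation}
The sets $\mathcal C_K$ increase with $K$ and their union is dense, so $T_Kh\to h$ in $L^2(\R)$ as $K\to\infty$.

\begin{lem}\label{Liso}
Let $h$ be a continuous function supported in $[-a,a]$, with $|h|\le M$.
\begin{enumerate}
\item $T_Kh$ is continuous and vanishes outside a bounded interval depending only on $K$, $a$ and $M$.
\item If $h$ is locally absolutely continuous in an open interval, then so is $T_Kh$, and $-K\le(T_Kh)'\le|h'|$ almost everywhere in that interval.
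\end{enumerate}
\end{lem}
\begin{proof}
Put $g(x)=h(x)+Kx$ and $G(x)=\int_0^xg$. Then $G(x)=Kx^2/2+U(x)$, where $|U|\le2aM$ and $U$ is constant on each side of $[-a,a]$. Define $R$ by $KR^2=8aM$. If $|x_0|\ge a+R$, then
$$
G(x)-G(x_0)-g(x_0)(x-x_0)=\frac K2(x-x_0)^2+U(x)-U(x_0)\ge0
$$
for every $x$. Hence the greatest convex minorant $G_*$ of $G$ is finite, and equals $G$ for $|x|\ge a+R$.

Let $Z=\{G_*=G\}$. The function $G_*$ is affine on each component of $\R\setminus Z$. At a point of $Z$ it touches $G$ from below, so by convexity it is differentiable there, with derivative $g$. Thus $g_*=G_*'$ is continuous and nondecreasing, equals $g$ on $Z$, and is locally constant off $Z$. For any nondecreasing function $q$, integration by parts gives
$$
\int(g-g_*)(q-g_*)\,dx=-\int(G-G_*)\,dq+\int(G-G_*)\,dg_*\le0,
$$
because $G-G_*$ is nonnegative, has compact support and vanishes on the support of $dg_*$. This inequality characterizes the projection, so $T_Kh=g_*-Kx$. Part 1 follows.

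Let $s<t$ belong to an interval as in part 2. If $[s,t]$ does not meet $Z$, then $g_*(t)=g_*(s)$. Otherwise $g_*(t)-g_*(s)=g(t')-g(s')$, where $s'$ and $t'$ are the first and the last points of $Z\cap[s,t]$. In both cases
$$
0\le g_*(t)-g_*(s)\le\int_s^t(h'+K)^+.
$$
So $T_Kh$ is locally absolutely continuous and $-K\le(T_Kh)'\le\max\{h',-K\}\le|h'|$.
\end{proof}

\begin{prop}\label{Ppos}
Assume that $E$ satisfies condition $\V$ and is not Sobolev removable. Then there are a nonzero finite positive measure $\mu_0$ on $E$, a continuous compactly supported function $v$, and a function $w\in L^2(\R^2)$ such that
\begin{equation}\label{ev}
\partial_xv=\mu_0+w,\qquad\partial_yv\in L^2(\R^2).
\end{equation}
\end{prop}
\begin{proof}
Take $u\in\Sob(E)\setminus W^{1,2}(\R^2)$. By Proposition \ref{Pvert}, $\partial_yu\in L^2$, and therefore $\partial_xu\notin L^2$. Define
$$
v_K(\cdot,y)=T_K\big(u(\cdot,y)\big).
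$$
By Lemma \ref{Liso}, $v_K$ has compact support. If $y_n\to y$, then by \eqref{econtr} the nondecreasing functions $v_K(x,y_n)+Kx$ converge in $L^2_{loc}(\R)$ to the continuous function $v_K(x,y)+Kx$. By monotonicity they converge locally uniformly. Hence $v_K$ is continuous.

Integrating \eqref{econtr} in $y$ we obtain
$$
\|v_K(\cdot,\cdot+t)-v_K\|\le\|u(\cdot,\cdot+t)-u\|\le|t|\,\|\partial_yu\|,
$$
so $\partial_yv_K\in L^2$. The distribution $\partial_xv_K+K$ is a positive measure. Let $\mu_K$ be its restriction to $E$. By part 2 of Lemma \ref{Liso}, off $E$ the distribution $\partial_xv_K$ is a function $w_K$ with $-K\le w_K\le|u_x|$. It has compact support, so $w_K\in L^2$. Since $m_2(E)=0$,
$$
\partial_xv_K=\mu_K+w_K .
$$
We are done if $\mu_K\ne0$ for some $K$, or if the same happens when $u$ is replaced by $-u$.

Suppose that all these measures vanish. Then $\partial_xv_K\le|u_x|$ for every $K$. By dominated convergence $v_K\to u$ in $L^2(\R^2)$, so $\partial_xu\le|u_x|$ in the sense of distributions. In the same way $-\partial_xu\le|u_x|$. Thus $\partial_xu\in L^2$, a contradiction.
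\end{proof}

\section{An obstacle problem for harmonic gradients}

Let $A$ be the Fourier multiplier on $L^2(\R^2)$ with symbol $\eta^2/(\xi^2+\eta^2)$, where $\xi,\eta$ are the variables dual to $x,y$. It is self-adjoint, satisfies $0\le A\le I$, and commutes with derivatives. If $h\in L^2$ has compact support, then $Ah=\partial_y^2\psi_h$. By Plancherel's theorem,
\begin{equation}\label{eweak}
\int\nabla(Ah)\cdot\nabla\varphi=\int\partial_yh\,\partial_y\varphi\qquad(h,\varphi\in W^{1,2}(\R^2)).
\end{equation}

\begin{lem}\label{Lobs}
Let $g\ge0$ be smooth and compactly supported. There is a function $h$ with $0\le h\le g$ such that $Ah\le1$ almost everywhere in $\R^2$ and
\begin{equation}\label{emass}
\int g\le\int h+\big(1+\langle Ag,g\rangle\big)^{1/2}\Big(\int h\Big)^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
Choose $\delta>0$ with $\delta\|g\|^2\le1$. For real $h\in L^2$ define
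$$
\Phi(h)=\min\Big\{g,\ \frac{(1+h-Ah)^+}{1+\delta}\Big\}.
$$
Since $\|I-A\|\le1$, the map $\Phi$ is a contraction of $L^2$ with constant $1/(1+\delta)$. If $h\in W^{1,2}$, then $\Phi(h)\in W^{1,2}$ and
$$
\|\nabla\Phi(h)\|\le\|\nabla g\|+\frac{\|\nabla h\|}{1+\delta}.
$$
So the iterates $\Phi^n(0)$ are bounded in $W^{1,2}$, and the fixed point $h$ of $\Phi$ belongs to $W^{1,2}$. Clearly $0\le h\le g$. With $A_\delta=A+\delta I$, the equation $h=\Phi(h)$ gives, almost everywhere,
\begin{equation}\label{eEL}
A_\delta h\le1\ \text{ where }h>0,\qquad A_\delta h\ge1\ \text{ where }h<g.
\end{equation}

Put $\varphi=(Ah-1)^+\in W^{1,2}$. By \eqref{eEL}, $h=0$ almost everywhere on the set $\{Ah>1\}$, and hence $\nabla h=0$ almost everywhere on that set. Outside it, $\nabla\varphi=0$ almost everywhere. Therefore \eqref{eweak} yields
$$
\int|\nabla\varphi|^2=\int\nabla(Ah)\cdot\nabla\varphi=\int\partial_yh\,\partial_y\varphi=0.
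$$
So $\varphi=0$, that is, $Ah\le1$.

Finally, the first inequality in \eqref{eEL} gives $\langle A_\delta h,h\rangle\le\int h$. The second one, together with the positivity of $A_\delta$, gives
$$
\int(g-h)\le\langle A_\delta h,g-h\rangle\le\langle A_\delta h,g\rangle\le\langle A_\delta h,h\rangle^{1/2}\langle A_\delta g,g\rangle^{1/2}.
$$
This proves \eqref{emass}.
\end{proof}

From now on, a superscript $\eps$ denotes convolution with a standard nonnegative mollifier supported in the disc $D(0,\eps)$.

\begin{prop}\label{Pobs}
Let $\mu_0,v,w$ be as in Proposition \ref{Ppos}. There is a nonzero measure $\mu$ with $0\le\mu\le\mu_0$ and $\partial_y^2\psi_\mu\le1$. Moreover,
\begin{equation}\label{egrowth}
\sup_{z}\mu(D(z,r))=o(r)\qquad\text{as }r\to0.
\end{equation}
\end{prop}
\begin{proof}
We have $\mu_0^\eps=\partial_xv^\eps-w^\eps$. Since $\xi^2\eta^2/(\xi^2+\eta^2)\le\eta^2$, it follows that
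$$
\langle A\mu_0^\eps,\mu_0^\eps\rangle^{1/2}\le\|A^{1/2}\partial_xv^\eps\|+\|A^{1/2}w^\eps\|\le\|\partial_yv\|+\|w\|.
$$
Let $h_\eps$ be the function given by Lemma \ref{Lobs} for $g=\mu_0^\eps$. As $\int\mu_0^\eps=\mu_0(E)>0$, inequality \eqref{emass} shows that $\int h_\eps\ge c>0$, with $c$ independent of $\eps$.

For $\eps<1$ the functions $h_\eps$ have bounded integrals and are supported in a fixed compact set. So, along a sequence $\eps\to0$, they converge weakly to a measure $\mu$ with $0\le\mu\le\mu_0$ and $\mu(E)\ge c$. Their potentials converge to $\psi_\mu$ as distributions. Since $\partial_y^2\psi_{h_\eps}=Ah_\eps\le1$, we get $\partial_y^2\psi_\mu\le1$.

Let $Q=(s,s+r)\times(t,t+r)$. By \eqref{ev} and the continuity of $v$,
$$
\mu_0(Q)=\int_t^{t+r}\big(v(s+r,y)-v(s,y)\big)\,dy-\int_Qw\le r\Big(\osc(v,Q)+\|w\|_{L^2(Q)}\Big).
$$
The last parenthesis tends to $0$ with $r$, uniformly in $Q$. This gives \eqref{egrowth}.
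\end{proof}

\begin{lem}\label{LC1}
Let $\mu$ be a compactly supported finite positive measure satisfying \eqref{egrowth} and $\partial_y^2\psi_\mu\le1$. Then $\psi_\mu\in C^1(\R^2)$.
\end{lem}
\begin{proof}
By \eqref{egrowth}, the integral of $|\log|z-\zeta||$ over $D(z,r)$ with respect to $\mu$ tends to $0$ with $r$, uniformly in $z$. So $\psi_\mu$ is continuous. Put $\Psi=x^2-y^2+\psi_\mu$. Then $\Delta\Psi=\mu$ and
\begin{equation}\label{esaddle}
\partial_y^2\Psi\le-1,\qquad\partial_x^2\Psi=\mu-\partial_y^2\Psi\ge\mu+1.
\end{equation}
Thus $\Psi$ is convex on horizontal lines and concave on vertical lines. Being locally bounded, it is locally Lipschitz.

Fix $p\in\C$ and let $\Psi_r(z)=(\Psi(p+rz)-\Psi(p))/r$. On each fixed disc $D(0,R)$, and for small $r$, these functions are Lipschitz with a constant independent of $R$ and $r$. The mass of $\Delta\Psi_r$ in $D(0,R)$ is $\mu(D(p,rR))/r$, which tends to $0$. Hence, along a sequence $r\to0$, the functions $\Psi_r$ converge locally uniformly to a harmonic Lipschitz function on $\R^2$. Such a function is linear. Restricting to the two axes, we see that the one-sided partial derivatives of $\Psi$ at $p$, which exist by convexity and concavity, coincide. So both partial derivatives exist at every point.

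By convexity, $\partial_x\Psi$ is the infimum of the continuous functions
$$
\frac{\Psi(x+t,y)-\Psi(x,y)}{t}
$$
over $t>0$, and it is their supremum over $t<0$. It is therefore both upper and lower semicontinuous in the plane. The same argument applies to $\partial_y\Psi$.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{proof}
That 1 implies 2 is Proposition \ref{Pimp}. That 2 implies 3 follows from Proposition \ref{Ppos}, Proposition \ref{Pobs} and Lemma \ref{LC1}. Since $m_2(E)=0$, the map in 4 cannot be affine, so 4 implies 1.

Assume 3. Let $\Psi=x^2-y^2+\psi_\mu$, which satisfies \eqref{esaddle}, and define
$$
F=\partial_x\Psi-i\,\partial_y\Psi.
$$
This map is continuous in $\C$. It is analytic off $E$ because $\Psi$ is harmonic there. The differential of its mollification is
$$
DF^\eps=\begin{pmatrix}\Psi^\eps_{xx}&\Psi^\eps_{xy}\\-\Psi^\eps_{xy}&-\Psi^\eps_{yy}\end{pmatrix}.
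$$
By \eqref{esaddle}, the symmetric part of this matrix is diagonal, with entries at least $1+\mu^\eps$ and $1$. Integrating along segments, we obtain
$$
\big(F^\eps(z)-F^\eps(z')\big)\cdot(z-z')\ge|z-z'|^2,
$$
where the dot is the scalar product of $\R^2$. Hence $|F^\eps(z)-F^\eps(z')|\ge|z-z'|$, and the same holds for $F$. So $F$ is injective and has closed range. By invariance of domain its range is also open, and $F$ is a homeomorphism of $\C$.

Let $E_\eps$ be the closed $\eps$-neighbourhood of $E$. The map $F^\eps$ is injective and
$$
\det DF^\eps=-\Psi^\eps_{xx}\Psi^\eps_{yy}+(\Psi^\eps_{xy})^2\ge\mu^\eps.
$$
Therefore $m_2(F^\eps(E_\eps))\ge\mu(E)$. Any neighbourhood of the compact set $F(E)$ contains $F^\eps(E_\eps)$ when $\eps$ is small. We conclude that $m_2(F(E))\ge\mu(E)>0$, which proves 4.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
If $E$ is conformally removable, so is each subset $E_j$. If every $E_j$ is conformally removable, then every $E_j$ is Sobolev removable by Theorem \ref{T1}, and so is $E$ by Proposition \ref{Punion}. Proposition \ref{Pimp} closes the circle.
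\end{proof}

\section{Some estimates for graphs}

Theorem \ref{T1} reduces our problem to a linear one, which we now solve under suitable hypotheses on the graph. For a continuous function $f:[0,1]\to\R$ put
$$
V_n(f)=n\sum_{j=1}^n\omega_j^3,\qquad\omega_j=\osc\Big(f,\Big[\frac{j-1}n,\frac jn\Big]\Big).
$$
The next proof is reminiscent of the commutator estimate in \cite{CET}, where a cubic quantity also governs the outcome.

\begin{prop}\label{Prem}
If $\liminf_{n\to\infty}V_n(f)<\infty$, then $\Gamma_{[0,1]}(f)$ is Sobolev removable.
\end{prop}
\begin{proof}
Extend $f$ continuously by constants, so that $\omega_j=0$ for $j\notin\{1,\dots,n\}$. Let $g$ and $\rho$ be the piecewise linear functions with nodes $j/n$ such that
$$
g(j/n)=f(j/n),\qquad\rho(j/n)=\omega_j+\omega_{j+1}+1/n.
$$
Put $\Omega_j=\omega_{j-1}+\omega_j+\omega_{j+1}$. On $[(j-1)/n,j/n]$ we have
$$
|f-g|\le\omega_j<\rho\le\Omega_j+1/n,\qquad|g'|+|\rho'|\le n\Omega_j.
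$$
Consequently
\begin{equation}\label{ecubic}
\int_\R\rho\,(|g'|+|\rho'|)^2\,dx\le C\,(V_n(f)+1),
\end{equation}
with an absolute constant $C$.

Fix a smooth function $\vartheta$ supported in $[-2,2]$ with $\vartheta(t)=t$ for $|t|\le1$, and define
$$
\Theta(x,y)=\rho(x)\,\vartheta\Big(\frac{y-g(x)}{\rho(x)}\Big).
$$
This function is supported in $U_n=\{|y-g(x)|\le2\rho(x)\}$, and $|\partial_x\Theta|\le C(|g'|+|\rho'|)$. By \eqref{ecubic}, $\|\partial_x\Theta\|^2\le C(V_n(f)+1)$. The derivative $\partial_y\Theta$ is Lipschitz, is bounded independently of $n$, and equals $1$ in a neighbourhood of $E=\Gamma_{[0,1]}(f)$.

Let $u\in\Sob(E)$ and let $\varphi$ be a test function. By Proposition \ref{Pvert}, $\partial_y(u\varphi)\in L^2$. The Lipschitz function $\varphi\,(1-\partial_y\Theta)$ has compact support in $\R^2\setminus E$. Integrating by parts, first in $x$ and then in $y$, we get
$$
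\int(u\,\partial_x\varphi+u_x\varphi)(1-\partial_y\Theta)=\int u\varphi\,\partial_x\partial_y\Theta=-\int\partial_y(u\varphi)\,\partial_x\Theta.
$$
The last integral is at most $C\|\partial_y(u\varphi)\|_{L^2(U_n)}(V_n(f)+1)^{1/2}$ in absolute value. The area of $U_n\cap\operatorname{supp}\varphi$ tends to $0$, because $f$ is uniformly continuous. Letting $n\to\infty$ along a sequence on which $V_n(f)$ is bounded, we obtain $\int(u\,\partial_x\varphi+u_x\varphi)=0$. So $\partial_xu=u_x$ and $u\in W^{1,2}(\R^2)$.
\end{proof}

In the opposite direction, we will spread a smooth profile over a nested family of intervals, independently at each height $y$. The hypothesis is that every height used by an interval is available to many of its subintervals.

\begin{prop}\label{Pnon}
Let $E$ be a compact set of area zero. Let $\sigma,\beta,C>0$ and $\tau\ge0$, and assume that
\begin{equation}\label{eexp}
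1+\sigma>2\tau+2\beta(1+\tau).
\end{equation}
Let $r_k$, $k\ge0$, be positive numbers with $2\le r_k/r_{k+1}\le Cr_k^{-\tau}$. For each $k$, let $\G_k$ be a family of closed intervals of length $r_k$ with disjoint interiors. Assume that $\G_0=\{I_0\}$ and that each interval of $\G_{k+1}$ is contained in one of $\G_k$, of which it is called a child. Suppose that each $I\in\G_k$ has an associated compactly supported function $\chi_I:\R\to[0,1]$, with $\chi_{I_0}\not\equiv0$, and that:
\begin{enumerate}
\item $\Lip(\chi_I)\le Cr_k^{-\beta}$.
\item If $\chi_I(y)>0$, then $\sum_J\chi_J(y)\ge(r_k/r_{k+1})^\sigma$, where $J$ runs over the children of $I$.
\item Every point of $I\times\{\chi_I>0\}$ lies within distance $\eps_k$ of $E$, where $\eps_k\to0$.
\end{enumerate}
Then $E$ is not Sobolev removable.
\end{prop}
\begin{proof}
Put $N_k=(r_k/r_{k+1})^\sigma$ and $D_k=2Cr_{k+1}^{-\beta}\,r_k/r_{k+1}$. For each child $J$ of $I\in\G_k$ define
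$$
q_J=\frac{\chi_J}{\max\{N_k,\sum_{J'}\chi_{J'}\}},
$$
where $J'$ runs over the children of $I$. There are at most $r_k/r_{k+1}$ of them, so, almost everywhere,
\begin{equation}\label{eq}
q_J\le\frac1{N_k},\qquad\sum_Jq_J\le1,\qquad|q_J'|\le\frac{D_k}{N_k},\qquad\sum_J|q_J'|\le D_k.
\end{equation}
By assumption 2, $\sum_Jq_J=1$ wherever $\chi_I>0$.

Define $p_{I_0}=\chi_{I_0}$ and $p_J=p_Iq_J$ for each child $J$ of $I$. Then $p_I>0$ implies $\chi_I>0$, so that
\begin{equation}\label{econs}
\sum_Jp_J=p_I,\qquad\sum_{I\in\G_k}p_I=\chi_{I_0}.
\end{equation}
Let $a_k=(r_k/r_0)^\sigma=(N_0\cdots N_{k-1})^{-1}$ and $R_k=Cr_0^{-\beta}+D_0+\dots+D_{k-1}$. The product rule, \eqref{eq}, \eqref{econs} and induction give, for $I\in\G_k$,
$$
p_I\le a_k,\qquad|p_I'|\le a_kR_k,\qquad\sum_{I\in\G_k}|p_I'|\le R_k.
$$
The function $g_I=\sum_J|p_J'|$ is at most $|p_I'|+D_kp_I$. Hence
\begin{equation}\label{egI}
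g_I\le a_kR_{k+1},\qquad\sum_{I\in\G_k}g_I\le R_{k+1}.
\end{equation}
Put $\kappa=\tau+\beta(1+\tau)$. We have $D_k\le C'r_k^{-\kappa}$, and $r_k$ decreases at least geometrically, so $R_{k+1}\le C'r_k^{-\kappa}$. Here $C'$ denotes constants independent of $k$.

Let $\ell_I$ be the continuous function which is $0$ to the left of $I$, linear on $I$, and $1$ to its right. Define
$$
u_k(x,y)=\sum_{I\in\G_k}p_I(y)\,\ell_I(x).
$$
By \eqref{econs}, $u_{k+1}-u_k$ vanishes unless $x$ belongs to some $I\in\G_k$, in which case it equals $\sum_Jp_J(y)(\ell_J(x)-\ell_I(x))$. So $|u_{k+1}-u_k|\le a_k$, and $u_k$ converges uniformly to a continuous function $u$. All the $p_I$ vanish outside the support of $\chi_{I_0}$. Therefore, by \eqref{egI},
$$
\|\partial_y(u_{k+1}-u_k)\|^2\le r_k\sum_{I\in\G_k}\int g_I^2\,dy\le C'r_ka_kR_{k+1}^2\le C'r_k^{1+\sigma-2\kappa}.
$$
The exponent is positive by \eqref{eexp}. Summing the square roots, we see that $\partial_yu\in L^2_{loc}(\R^2)$.

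On the other hand, $\partial_xu_k$ is nonnegative, has total mass $\int\chi_{I_0}>0$, and is supported within distance $\eps_k$ of $E$. So $\partial_xu$ is a nonzero positive measure on $E$. If $\varphi$ is a test function equal to $1$ near $E$, then $\varphi u$ belongs to $\Sob(E)$ but not to $W^{1,2}(\R^2)$.
\end{proof}

\section{Functions of Weierstrass type}

Let $f$ be as in \eqref{eW} and put $\lambda=b^{-\alpha}$. An affine change in the vertical variable does not affect Sobolev removability. So we may assume that the range of $\phi$ is $[-1,1]$, in which case $\Lambda=\Lip(\phi)\ge4$. From
\begin{equation}\label{ehol}
|f(x)-f(x')|\le\sum_{n=0}^\infty\lambda^n\min\{2,\Lambda b^n|x-x'|\}
\end{equation}
we see that $f\in Lip_{\alpha'}$ whenever $\alpha'\le\alpha$ and $\alpha'<1$.

Consider the partial sums $S_n(x)=\sum_{j<n}\lambda^j\phi(b^jx+\theta_j)$. To a closed interval $I$ of length $b^{-n}$, $n\ge1$, with center $c_I$, we associate the function
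$$
\chi_I(y)=\big(1-2\lambda^{-n}|y-S_n(c_I)|\big)^+.
$$
The children of $I$ will be the $\lfloor b\rfloor$ consecutive closed intervals of length $b^{-n-1}$ starting at its left endpoint. The following count is of the kind used for large $b$ in \cite{MW}.

\begin{lem}\label{Lcount}
Assume that $\lambda b>32\Lambda$. If $\chi_I(y)>0$, then $\sum_J\chi_J(y)\ge\lambda b/(32\Lambda)$, where $J$ runs over the children of $I$.
\end{lem}
\begin{proof}
Since $\lambda b\ge2$, we have $\Lip(S_n)\le2\Lambda(\lambda b)^{n-1}$. So, for $x\in I$,
\begin{equation}\label{eflat}
|S_n(x)-S_n(c_I)|\le\frac{\Lambda\lambda^n}{\lambda b}\le\frac{\lambda^n}2.
\end{equation}
The function $S_{n+1}-S_n$ runs through a full period on $I$, so it takes both values $\pm\lambda^n$ there. As $|y-S_n(c_I)|<\lambda^n/2$, there is $x_0\in I$ with $S_{n+1}(x_0)=y$.

Put $\rho=\lambda b/(8\Lambda)$, and note that $4<\rho<b/2$. If $|c_J-x_0|\le\rho\,b^{-n-1}$, then
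$$
|S_{n+1}(c_J)-y|\le2\Lambda(\lambda b)^n\rho\,b^{-n-1}=\frac{\lambda^{n+1}}4,
$$
and hence $\chi_J(y)\ge1/2$. The interval $I$ contains a subinterval of length $\rho\,b^{-n-1}$ having $x_0$ as an endpoint. That subinterval contains the centers of at least $\rho-2\ge\rho/2$ children. So the sum is at least $\rho/4$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T3} and \ref{T4}]
If $f\in Lip_{2/3}$ on $[0,1]$, then $V_n(f)$ is bounded. Propositions \ref{Prem} and \ref{Pimp}, with an affine change of interval, give part 1 of Theorem \ref{T3}. By \eqref{ehol}, part 1 of Theorem \ref{T4} is a particular case.

Assume now the hypotheses of part 2 of Theorem \ref{T4}. Choose a subinterval $I_0$ of the given interval, of length $b^{-n_0}$ with $n_0\ge1$. Let $\G_k$ be the family of its descendants of generation $k$, so that $r_k=b^{-n_0-k}$. We apply Proposition \ref{Pnon} to the graph of $f$ over the given interval, with
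$$
\tau=0,\qquad\beta=\alpha,\qquad b^\sigma=\frac{b^{1-\alpha}}{32\Lambda}.
$$
The condition $b^{1-\alpha}>32\Lambda$ gives $\sigma>0$ and $b>2$. The condition $b^{2-3\alpha}>32\Lambda$ says that $1+\sigma>2\alpha$, which is \eqref{eexp}. Assumption 1 is clear and assumption 2 is Lemma \ref{Lcount}. If $J$ is one of our intervals, of length $b^{-n}$, and $(x,y)\in J\times\{\chi_J>0\}$, then \eqref{eflat} gives
$$
|y-f(x)|\le\lambda^n+\frac{\lambda^n}{1-\lambda}.
$$
This is assumption 3. So the graph is not Sobolev removable and, by Theorem \ref{T1}, it is not conformally removable.

Part 2 of Theorem \ref{T3} follows by taking $f=f_{b,\alpha}$ with $b$ large.
\end{proof}

\section{Proof of Theorem \ref{T5}}

We first give a deterministic criterion. A function $f$ has a continuous \textbf{local time} on an interval $I$ if the image under $f$ of Lebesgue measure on $I$ has a continuous density $L_I$. Note that $L_I$ vanishes outside $f(I)$, and that it is additive in $I$.

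\begin{prop}\label{Ploc}
Let $0<H<2/3$ and $\gamma>0$. Let $f:[0,1]\to\R$ be continuous, with a continuous local time on every dyadic interval. Assume that for each $\eps>0$, and all dyadic intervals $I$ of sufficiently small length $r$,
\begin{equation}\label{eloc}
\osc(f,I)\le r^{H-\eps},\quad L_I\le r^{1-H-\eps},\quad|L_I(y)-L_I(y')|\le r^{1-H-\eps}\Big(\frac{|y-y'|}{r^H}\Big)^\gamma.
\end{equation}
Then the graph of $f$ is not Sobolev removable over any nondegenerate compact subinterval of $[0,1]$.
\end{prop}
\begin{proof}
For $0<\tau<1$ put
$$
\delta=\tau^2,\qquad\eps=\tau^3/4,\qquad\sigma=1-H-3\tau,\qquad\beta=H+2\delta/\gamma.
$$
Since $2-H>2H$, we can fix $\tau$ so small that $\sigma>0$ and \eqref{eexp} holds. Choose a dyadic interval $I_0$ inside the given one. Its length $r_0$ will be taken small enough for \eqref{eloc} and the inequalities below to hold. Let $r_{k+1}$ be the largest power of $2$ not exceeding $r_k^{1+\tau}$, so that $2\le r_k/r_{k+1}\le2r_k^{-\tau}$. Let $\G_k$ be the family of dyadic subintervals of $I_0$ of length $r_k$.

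For $I\in\G_k$ write $r=r_k$, $s=r_{k+1}$, and define
$$
Y_I=\{y:L_I(y)\ge2r^{1-H+\delta}\},\qquad\chi_I(y)=\big(1-r^{-\beta}\dist(y,Y_I)\big)^+,
$$
with $\chi_I=0$ if $Y_I$ is empty. Assumption 1 of Proposition \ref{Pnon} is clear. The function $L_{I_0}$ has integral $r_0$ and is supported in an interval of length at most $r_0^{H-\eps}$. So its maximum is at least $r_0^{1-H+\eps}\ge2r_0^{1-H+\delta}$, and $\chi_{I_0}\not\equiv0$.

Suppose that $\chi_I(y)>0$. By the last inequality in \eqref{eloc},
\begin{equation}\label{elow}
L_I(y)\ge2r^{1-H+\delta}-r^{1-H-\eps+2\delta}\ge r^{1-H+\delta}.
\end{equation}
In particular $y\in f(I)$, which gives assumption 3.

It remains to check assumption 2. If a child $J$ of $I$ has $L_J(y)>0$, then $f(J)$ lies within distance $s^{H-\eps}$ of $y$. The total length of such children is therefore at most $2s^{H-\eps}\sup L_I$, and their number is at most $2s^{H-1-\eps}r^{1-H-\eps}$. Hence the children with $y\notin Y_J$ contribute to the sum $L_I(y)=\sum_JL_J(y)$ at most
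$$
4s^{\delta-\eps}r^{1-H-\eps}\le4r^{1-H+\delta}\,r^{\tau\delta-(2+\tau)\eps}\le4r^{1-H+\delta}\,r^{\eps}\le\frac12r^{1-H+\delta}.
$$
By \eqref{elow}, the remaining children contribute at least $\frac12r^{1-H+\delta}$. Each of them has $\chi_J(y)=1$ and $L_J(y)\le s^{1-H-\eps}$. So
$$
\sum_J\chi_J(y)\ge\frac12\Big(\frac rs\Big)^{1-H}r^\delta s^\eps\ge\Big(\frac rs\Big)^{1-H}r^{3\delta}\ge\Big(\frac rs\Big)^{\sigma}.
$$
Here we have used that $r^\delta\le1/2$, that $s^\eps\ge r^{3\eps}\ge r^\delta$, and that $r^\delta\ge(s/r)^\tau$. Proposition \ref{Pnon} now applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
For $I=[a,a+r]$, the process
\begin{equation}\label{escale}
t\mapsto r^{-H}\big(B(a+rt)-B(a)\big),\qquad0\le t\le1,
\end{equation}
has the same law as $B$ on $[0,1]$. The variable $M=\max_{[0,1]}|B|$ has moments of all orders.

If $H\ge2/3$, then $\mathbb E\,V_n(B)\le8n^{2-3H}\,\mathbb E\,M^3$ is bounded. By Fatou's lemma, $\liminf V_n(B)<\infty$ almost surely. By Propositions \ref{Prem} and \ref{Pimp}, $\Gamma_{[0,1]}(B)$ is conformally removable, and so are its subarcs.

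Let $H<2/3$. We use the following classical result of Berman (\cite{Ber}; see also \cite{GH} and \cite{Xi}). Almost surely $B$ has a continuous local time $L$ on $[0,1]$, and there is $\gamma_0\in(0,1)$ such that, for every even integer $m\ge2$,
$$
\mathbb E\,|L(y)-L(y')|^m\le C_m|y-y'|^{m\gamma_0}\qquad(y,y'\in\R).
$$
Fix $0<\gamma<\gamma_0$. By Kolmogorov's criterion, the $\gamma$-H\"older seminorm $X_j$ of $L$ on $[j,j+1]$ has moments of all orders, bounded uniformly in $j$. Since $L$ vanishes outside $[-M,M]$, its seminorm on $\R$ is at most $X=\sum_{|j|\le M+1}X_j$, and $L\le(2M)^\gamma X$. By the Minkowski and Cauchy--Schwarz inequalities, $X$ has moments of all orders too.

Apply this to the process \eqref{escale}. If $\widetilde L$ is its local time, then
$$
L_I(y)=r^{1-H}\widetilde L\big(r^{-H}(y-B(a))\big).
$$
By Markov's inequality, the probability that \eqref{eloc} fails for a given dyadic interval of length $r$ is at most $C_\eps r^2$. There are $1/r$ such intervals. The Borel--Cantelli lemma, applied to a sequence of values of $\eps$ tending to $0$, shows that $B$ almost surely satisfies the hypotheses of Proposition \ref{Ploc}. Theorem \ref{T1} finishes the proof.
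\end{proof}

\section{Remarks and questions}

\begin{enumerate}
\item Theorem \ref{T1} has a consequence for conformal welding. Let $\Gamma$ be a Jordan curve of area zero containing a non-removable graph, for instance a Brownian one, and let $F$ be the map in part 4 of the theorem. Then $\Gamma$ and $F(\Gamma)$ have the same welding homeomorphism. They are not M\"obius equivalent, because $F(\Gamma)$ has positive area.

\item Condition $\V$ provides a direction in which the functions of $\Sob(E)$ are absolutely continuous. We use it to bound the vertical derivative of $v_K$ in Proposition \ref{Ppos}. We do not know what should replace the operators $T_K$ when there is no such direction. Does Jones' question have a positive answer for all Jordan curves?

\item For a general $\phi$, some restriction is needed in part 2 of Theorem \ref{T4}. If $b$ is an integer, $\theta_n=0$ and $\phi(x)=g(x)-b^{-\alpha}g(bx)$ with $g$ smooth and $1$-periodic, then $f=g$. For the classical function $f_{b,\alpha}$ we expect non-removability for all $b>1$ and $\alpha<2/3$. By Proposition \ref{Ploc}, it would be enough to establish \eqref{eloc} with $H=\alpha$.

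\item The proof of Theorem \ref{T1} relies on the fact that a planar harmonic gradient is conformal up to a reflection. In higher dimensions a harmonic gradient need not even be quasi-regular, as discussed in \cite{DLN}. What is the critical H\"older exponent for the quasiconformal removability of graphs in $\R^{d+1}$ when $d\ge2$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{BBBB} R. E. Barlow, D. J. Bartholomew, J. M. Bremner and H. D. Brunk, \emph{Statistical inference under order restrictions}, Wiley, 1972.

\bibitem{Ber} S. M. Berman, Local nondeterminism and local times of Gaussian processes, \emph{Indiana Univ. Math. J.} 23 (1973), 69--94.

\bibitem{Bes} A. S. Besicovitch, On sufficient conditions for a function to be analytic, and on behaviour of analytic functions in the neighbourhood of non-isolated singular points, \emph{Proc. London Math. Soc.} 32 (1931), 1--9.

\bibitem{Bi} C. J. Bishop, Some homeomorphisms of the sphere conformal off a curve, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 19 (1994), 323--338.

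\bibitem{CET} P. Constantin, W. E and E. S. Titi, Onsager's conjecture on the energy conservation for solutions of Euler's equation, \emph{Comm. Math. Phys.} 165 (1994), 207--209.

\bibitem{DM} C. Doherty and J. Miller, On the Sobolev removability of the graph of one-dimensional Brownian motion, arXiv preprint, 2023.

\bibitem{DLN} J. J. Donaire, J. G. Llorente and A. Nicolau, Boundary values of harmonic gradients and differentiability of Zygmund and Weierstrass functions, arXiv:1202.0147.

\bibitem{GH} D. Geman and J. Horowitz, Occupation densities, \emph{Ann. Probab.} 8 (1980), 1--67.

\bibitem{Ha} G. H. Hardy, Weierstrass's non-differentiable function, \emph{Trans. Amer. Math. Soc.} 17 (1916), 301--325.

\bibitem{Jo} P. W. Jones, On removable sets for Sobolev spaces in the plane, in \emph{Essays on Fourier analysis in honor of Elias M. Stein}, Princeton Univ. Press, 1995, 250--267.

\bibitem{JS} P. W. Jones and S. K. Smirnov, Removability theorems for Sobolev functions and quasiconformal maps, \emph{Ark. Mat.} 38 (2000), 263--279.

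\bibitem{K1} R. Kaufman, Fourier--Stieltjes coefficients and continuation of functions, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 9 (1984), 27--31.

\bibitem{K2} R. Kaufman, Plane curves and removable sets, \emph{Pacific J. Math.} 125 (1986), 409--413.

\bibitem{MW} R. D. Mauldin and S. C. Williams, On the Hausdorff dimension of some graphs, \emph{Trans. Amer. Math. Soc.} 298 (1986), 793--803.

\bibitem{Nt} D. Ntalampekos, Non-removability of the Sierpi\'nski gasket, \emph{Invent. Math.} 216 (2019), 519--595.

\bibitem{RS} H. Ren and W. Shen, A dichotomy for the Weierstrass-type functions, \emph{Invent. Math.} 226 (2021), 1057--1100.

\bibitem{Sh} W. Shen, Hausdorff dimension of the graphs of the classical Weierstrass functions, \emph{Math. Z.} 289 (2018), 223--266.

\bibitem{Te} N. Tecu, Removability of H\"older graphs for continuous Sobolev functions, arXiv preprint, 2010.

\bibitem{Uy} N. X. Uy, Removable sets of analytic functions satisfying a Lipschitz condition, \emph{Ark. Mat.} 17 (1979), 19--27.

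\bibitem{Xi} Y. Xiao, H\"older conditions for the local times and the Hausdorff measure of the level sets of Gaussian random fields, \emph{Probab. Theory Related Fields} 109 (1997), 129--157.

\bibitem{Yo} M. Younsi, On removable sets for holomorphic functions, \emph{EMS Surv. Math. Sci.} 2 (2015), 219--254.

\bibitem{W} \emph{Hausdorff dimension of graphs of Weierstrass-type functions}, preprint, arXiv:2612.15169, 2026.

\end{thebibliography}

\end{document}
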